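\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lma}[Thm]{Lemma}
\newtheorem{conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\brq}{^{[q]}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\ehk}{\e_{HK}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}

\title[Hilbert-Kunz multiplicity and embedding codimension]{Sharp estimates of Hilbert-Kunz multiplicities for local rings of fixed embedding codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Watanabe-Yoshida inequality to higher embedding codimension. There is an absolute constant $\kappa>0$ such that, in every prime characteristic and for $1\le c\le\kappa d$, the generic complete intersection of $c$ equations of order two has the least Hilbert-Kunz multiplicity among formally unmixed local rings of dimension $d$ and embedding codimension at least $c$. This follows from a gap theorem: unless a ring is a complete intersection whose tangent cone is a complete intersection of quadrics, its value of $\ehk-1$ exceeds that of the quadric by a factor exponential in $d$.
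\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m,K)$ be a Noetherian local ring of dimension $d$ and prime characteristic $p$. We write $\lambda$ for length, $\e(R)$ for the Hilbert-Samuel multiplicity, and $q\geq p$ for a power of $p$. The ideal $I\brq$ is generated by the $q$th powers of the elements of $I$. The ring $R$ is {\it formally unmixed} when $\dim\widehat R/\fp=d$ for every associated prime $\fp$ of $\widehat R$.

\begin{Def}
1. The {\it Hilbert-Kunz multiplicity} of $R$ is the limit $\ehk(R)=\lim_{q}\lambda(R/\m\brq)/q^d$, which exists by \cite{Mo}. We put $\epsilon_R=\ehk(R)-1$.

2. The {\it embedding codimension} of $R$ is $\dim_K\m/\m^2-d$.

3. We call $R$ a {\it quadratic complete intersection} if
$$\widehat R\cong K[[z_1,\dots,z_{d+c}]]/(f_1,\dots,f_c)$$
for some $c\geq0$, where the $f_i$ have order two and their leading forms are a regular sequence.
\end{Def}

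Our starting point is the following prediction.

\begin{conj}[Watanabe-Yoshida \cite{WY}]\label{wy}
Let $p>2$ and $R_{p,d}=\overline{\mathbf F}_p[[x_0,\dots,x_d]]/(x_0^2+\dots+x_d^2)$. Every formally unmixed nonregular local ring $R$ of dimension $d\geq 1$ and characteristic $p$ satisfies $\ehk(R)\geq\ehk(R_{p,d})$.
\end{conj}

\begin{Rem}
For $d\le4$ see \cite{WY}. Aberbach and Enescu \cite{AE2} settled $d=5,6$ and the case $\e(R)\le5$, and dimension $7$ is treated in \cite{CA}. The conjecture holds for complete intersections \cite{ES, CR}, and for licci and generic determinantal ideals \cite{CM}. Castillo-Rey and Mudrak \cite{CM} also bound complete intersections of embedding codimension at least two from below by an intersection of two quadrics. For arbitrary rings, the lower bounds on $\epsilon_R$ in \cite{AE1, AE2, CDHZ, Hu} decay faster than any exponential; a typical one is $1/(d!\,d^d)$. See \cite{PSSY} for a recent account.
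\end{Rem}

\begin{Rem}
Put
$$\theta=\theta_p=\frac1{p\sin(\pi/2p)},\qquad\text{so that}\qquad \frac2\pi<\theta\le\frac1{\sqrt2}.$$
Meng's formula \cite{Me} for $\ehk(R_{p,d})$ shows that $\ehk(R_{p,d})-1$ has the order of magnitude $\theta^d$. This is the scale against which our bounds should be read.
\end{Rem}

\begin{Def}
For $c\geq1$, let $R_{p,d,c}$ be the quotient of the power series ring in $z_1,\dots,z_{d+c}$ by the series $\sum_{|\alpha|\geq2}a_{i\alpha}z^\alpha$, $1\le i\le c$. Here the $a_{i\alpha}$ are indeterminates and the ground field is $\mathbf F_p(a_{i\alpha})$.
\end{Def}

This ring is a quadratic complete intersection of dimension $d$ and embedding codimension $c$. For odd $p$ the Morse lemma gives $\ehk(R_{p,d,1})=\ehk(R_{p,d})$. Thus the case $c=1$ of the next theorem is Conjecture~\ref{wy} for all large $d$.

\begin{Thm}\label{min}
There is an absolute constant $\kappa>0$ with the following property. Let $1\le c\le\kappa d$, and let $R$ be a formally unmixed local ring of dimension $d$, of any prime characteristic $p$, and of embedding codimension at least $c$. Then
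$$\ehk(R)\geq\ehk(R_{p,d,c}),$$
and equality forces $R$ to be a quadratic complete intersection.
\end{Thm}

The main ingredient is a gap theorem.

\begin{Thm}\label{gap}
There is an absolute constant $d_0$ such that every formally unmixed local ring $R$ of dimension $d\geq d_0$ and prime characteristic $p$ with
$$\ehk(R)\le1+(1.02\,\theta_p)^d$$
is a quadratic complete intersection.
\end{Thm}

In small embedding codimension the estimate is explicit, and for large $p$ it has the optimal exponential rate. Put $\eta=3\sqrt3/(2\pi)=0.8269\ldots$

\begin{Thm}\label{explicit}
Let $R$ be formally unmixed, of embedding codimension $c$ and dimension $d\geq2c+2$. Assume that $R$ is not a quadratic complete intersection.

(i) We have $\epsilon_R\geq\frac16(1.143)^{d-2c-2}\,\theta^{d+1}$.

(ii) If $p\geq60\sqrt d$, then $\epsilon_R\geq\frac1{36}\theta^{2c+2}\eta^{d-2c-1}$. For such $p$, the hypersurface $x_0^3+\dots+x_d^3=0$ has $\epsilon\le10\eta^d$.
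\end{Thm}

We have not computed $\kappa$ or $d_0$, and we do not decide Conjecture~\ref{wy} in the remaining dimensions. A linear restriction on $c$ is necessary in Theorem~\ref{min}; see Remark~\ref{range}.

Section 3 studies a numerical invariant of a single power series. It comes from the positive character of the Han-Monsky representation ring \cite{HM}, whose characters are also used in \cite{Me}. In Section 4 we let a smooth point approach the closed point, in a variant of the semicontinuity method of \cite{ES}, and examine the limit of the second fundamental form. The use of that form to recognize complete intersections is familiar in projective geometry \cite{La, IR}. Section 5 handles a large second fundamental form. It combines the concavity behind the radical extensions of \cite{AE1, AE2, CDHZ} with J.~Watanabe's use of Sperner theory \cite{Wa}. Section 6 bounds $\ehk(R_{p,d,c})$ from above, and Section 7 completes the proofs.

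\section{Conventions and background}

Two elementary facts will be used repeatedly. First, if $M/gM$ has finite length, then $a\mapsto\lambda(M/g^aM)$ is concave, because $g$ maps $g^aM/g^{a+1}M$ onto $g^{a+1}M/g^{a+2}M$. In particular,
\begin{equation}\label{concave}
\lambda(M/g^aM)\geq\frac aq\,\lambda(M/g^qM)\qquad(0\le a\le q).
\end{equation}
Second, the colength of an ideal of $K[[z]]$ containing $(z)\brq$ is the corank of a matrix. It therefore cannot drop when indeterminate coefficients are specialized.

We collect the results that we quote.

\begin{Thm}\label{known}
(i) For a local ring $R$ of dimension $d$ and characteristic $p$ we have $\lambda(R/\m\brq)\geq q^d$. For $\m$-primary ideals $\fb\subseteq\fa$ we have $\lambda(\fa\brq/\fb\brq)\le\lambda(\fa/\fb)\lambda(R/\m\brq)$.

(ii) If $R$ is formally unmixed, $d\geq2$ and $\epsilon_R\le1/\e(R)$, then $R$ is Cohen-Macaulay.

(iii) Let $T$ be an excellent local domain and $t\neq0$ a nonunit. Suppose that $tT$ has a single minimal prime $\fp$, that $tT_\fp=\fp T_\fp$, and that $T/\fp$ is normal. Then $tT=\fp$.

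(iv) The monomials of $K[S_1,\dots,S_j]/(S)\brq$ can be partitioned into saturated divisibility chains, each symmetric about the middle degree.
\end{Thm}

\begin{proof}
The first inequality in (i) is in \cite{Ku}, and the second follows by taking a composition series. For (ii) see \cite{BE} or \cite[Theorem 2.4(iii)]{AE2}. Statement (iii) is Hironaka's lemma \cite[5.12.8]{EGA}, and (iv) is proved in \cite{BTK}.
\end{proof}

\begin{Rem}\label{reduce}
Completing $R$ and extending a coefficient field to its algebraic closure does not change the Hilbert-Kunz function, the embedding codimension, or whether $R$ is a quadratic complete intersection. It also preserves formal unmixedness. If $\ehk(R)<2$, the associativity formula shows that the resulting ring is a domain. So in our lower bounds we may assume that $R=K[[z_1,\dots,z_n]]/I$, with $K$ algebraically closed and $I\subseteq(z)^2$ prime.
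\end{Rem}

Let $R=K[[z]]/I$ be a domain of dimension $d$ over any field. Put $V=K[[\tau]]$, with fraction field $L$ and $\tau$-adic absolute value $|\cdot|$, and put $\cR=V[[z]]/IV[[z]]=R[[\tau]]$. A bar denotes reduction modulo $\tau$. {\it Coordinates} are $n$ elements of $V[[z]]$ whose reductions generate $(z)$.

A {\it point} is a zero $P\in(\tau V)^n$ of $I$. We let $(\cO_P,\m_P)$ be the completion of the localization of $\cR$ at the prime $(z-P)$. It has dimension $d$ and residue field $L$. When $K$ is algebraically closed, the integral closure of $V$ in a finite extension of $L$ is again a power series ring over $K$. In that case we allow points over all such extensions, and enlarge $V$ as needed.

\begin{Lma}\label{special}
Let $\fa\subseteq V[[z]]$ be an ideal such that $R/\bar\fa R$ has finite length. Then, for distinct points $P_1,\dots,P_s$,
$$\lambda(R/\bar\fa R)\geq\sum_i\lambda(\cO_{P_i}/\fa\cO_{P_i}).$$
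\end{Lma}

\begin{proof}
The $V$-module $\cR/\fa\cR$ is generated by $\lambda(R/\bar\fa R)$ elements. The nonzero rings $\cO_{P_i}/\fa\cO_{P_i}$ are distinct local factors of the Artinian ring $(\cR/\fa\cR)\otimes_VL$.
\end{proof}

\section{Jordan block estimates for a power series}

Let $F$ be a field of characteristic $p$ and $g\in F[[x_1,\dots,x_r]]$ a nonunit. Put $B_q=F[[x]]/(x)\brq$, $B=B_p$, and
$$\Delta_q(a)=q^{-r}\lambda(B_q/g^aB_q)-a/q\qquad(0\le a\le q).$$
This function is concave and vanishes at $0$ and $q$. Flatness of Frobenius gives $\Delta_q(aq/p)=\Delta_p(a)$.

With $T$ acting as $g$, the module $B$ is a direct sum of blocks $\delta_m=F[T]/(T^m)$, $1\le m\le p$. Let $n_m$ be their multiplicities, and set
$$[m]=\frac{\sin(\pi m/p)}{\sin(\pi/p)},\qquad\chi(g)=p^{-r}\sum_mn_m[m].$$
From $\sin\pi s\geq\pi s(1-s)$ on $[0,1]$ and $|\sin m\phi|\le m|\sin\phi|$ we get
\begin{equation}\label{sine}
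m(p-m)/p\le[m]\le\min(m,p-m).
\end{equation}
In particular $0\le\chi(g)\le1=\chi(0)$.

Put $\omega(a,m)=\min(a,m)-am/p$, so that $p^r\Delta_p(a)=\sum n_m\omega(a,m)$. The numbers $\beta_a=2[a]-[a-1]-[a+1]$, $0<a<p$, are positive and have sum $2$. Comparing second differences in $m$ gives $[m]=\sum_a\beta_a\omega(a,m)$. Therefore
\begin{equation}\label{average}
\chi(g)=\sum_{a=1}^{p-1}\beta_a\Delta_p(a).
\end{equation}
So $\chi$ cannot drop under specialization. It is clearly unaffected by coordinate changes and field extensions.

A graded block is called a {\it string}. Its {\it center} is the mean of its degrees, and it is {\it short} if its length is less than $p$. Let $T$ act on tensor products as $T\otimes1+1\otimes T$. Then $\delta_p\otimes\delta_m\cong\delta_p^{\oplus m}$, and $\delta_2\otimes\delta_m\cong\delta_{m+1}\oplus\delta_{m-1}$ for $m<p$ (see \cite{HM}). For strings, both summands in the second formula are centered at the sum of the two centers. By induction on $m$, we obtain two rules:
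\begin{itemize}
\item the additive function $\delta_m\mapsto[m]$ is multiplicative on tensor products;
\item all short strings in a tensor product of two strings are centered at the sum of the two centers.
\end{itemize}

\begin{Lma}\label{chi}
(i) If $f$ and $g$ use disjoint sets of variables, then $\chi(f+g)=\chi(f)\chi(g)$. Moreover, $\chi(x_1x_2)=\theta^2$.

(ii) If $a\le q/2$, then $\lambda(B_q/g^aB_q)\geq aq^{r-1}(1+\chi(g)/2)$.

(iii) We have $\Delta_p(a)\le\chi(g)$ and $\Delta_q(a)\le3\chi(g)$ for all $a$.
\end{Lma}

\begin{proof}
The first rule gives the product formula. The element $x_1x_2$ has one block of length $p$ and two of each smaller length, and $2\sum_{m<p}[m]=\sin^{-2}(\pi/2p)$. This proves (i).

Concavity gives $\Delta_q(a)\geq(a/q)\max\Delta_q$ for $a\le q/2$. Since $\max\Delta_q\geq\chi(g)/2$ by \eqref{average}, we get (ii). By \eqref{sine} we have $\omega(a,m)\le\omega(m,m)\le[m]$, so $\Delta_p\le\chi(g)$. The same concavity inequality, at $a/q=\lfloor p/2\rfloor/p\geq1/3$, finishes (iii).
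\end{proof}

\begin{Lma}\label{split}
Let $u$ be a set of $2s$ further variables, and let $k\in\{3,4\}$. Suppose that $G\in F[[u,x]]$ has order at least two, that its quadratic part involves only $u$, and that $G(0,x)\in(x)^k$. Then $\chi(G)\geq\theta^{2s}\chi(g)$ for some series $g\in(x)^k$ in the variables $x$, over an extension of $F$.
\end{Lma}

\begin{proof}
Adding an indeterminate multiple of a hyperbolic form in $u$ does not increase $\chi$. After extending $F$ and changing $u$ linearly, we may thus assume that the quadratic part is $H=\sum_{i\le s}u_iu_i'$. The equations $\partial_uG=0$ have a solution $u=\psi(x)$ with entries in $(x)^2$, and $g=G(\psi(x),x)$ lies in $(x)^k$. After translating $u$ by $\psi$, we have $G-g-H\in(u)^2(u,x)$. Write this difference as $\sum(u_ia_i+u_i'a_i')$ with $a_i,a_i'\in(u)(u,x)$. The substitution $u_i\mapsto u_i-a_i'$, $u_i'\mapsto u_i'-a_i$ raises its order. Iterating transforms $G$ into $H+g$, and Lemma~\ref{chi}(i) applies.
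\end{proof}

Shift the grading of $B$ so that it is symmetric about $0$. Suppose that $B$ is written as a direct sum of strings whose degrees advance in steps of $k$. Evaluating Hilbert series at $\exp(2\pi i/kp)$ and using the triangle inequality, we find
\begin{equation}\label{fourier}
\sum_{\text{strings}}[\text{length}]\geq\left(\frac{\sin(\pi/k)}{\sin(\pi/kp)}\right)^r.
\end{equation}
This bounds $\chi$ for forms of degree $k$. The next lemma lets us deal with terms of higher order.

\begin{Lma}\label{window}
Let $g\in(x)^k$, and let $f$ be its part of degree $k$. Let $\xi_j\in B$ be homogeneous elements such that the $f^i\xi_j$, $0\le i<p$, are linearly independent, and let $B'$ be a graded complement of their span. Then the function $\Delta_p$ of $g$ satisfies
$$p^r\Delta_p(a)\geq\dim B'_{[-ka/2,\,ka/2)}-\frac ap\dim B'.$$
\end{Lma}

\begin{proof}
The elements $g^i\xi_j$ have leading forms $f^i\xi_j$. They span a free $F[T]/(T^p)$-submodule $M$, which is injective and hence a direct summand. So $C=B/M$ satisfies $p^r\Delta_p(a)=\dim C/g^aC-(a/p)\dim C$. With the quotient filtration, $C$ has the same graded dimensions as $B'$. As $g^a$ maps $C_{\geq-ka/2}$ into $C_{\geq ka/2}$, its rank is at most $\dim B'_{<-ka/2}+\dim B'_{\geq ka/2}$.
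\end{proof}

\begin{Lma}\label{quartic}
If $r$ is even and $g\in(x)^4$, then $\chi(g)\geq\big(\sqrt2\cos(\pi/4p)\,\theta\big)^r$.
\end{Lma}

\begin{proof}
Put $T_i=x_i^2$ if $p$ is odd, and $T_i=x_{2i-1}x_{2i}$ if $p=2$. As a graded module over $F[T_1,T_2,\dots]$, the ring $B$ is a direct sum of modules $N=\bigotimes_iF[T_i]/(T_i^{m_i})$, with every factor centered at $0$. The $m_i$ take two consecutive values: $(p\pm1)/2$ if $p$ is odd, and $1,2$ if $p=2$. Hence all even $m_i$ are equal.

Given $N$, arrange the indices with $m_i$ even in pairs, leaving out at most one, and set
$$f_N=\sum_{\text{pairs }\{i,j\}}T_iT_j+\sum_{i\text{ unpaired}}T_i^2.$$
The strings of $T_iT_j$ on a pair of factors are centered at $0$, and so are those of $T_i^2$ on a factor of odd length. A leftover even factor gives two strings with centers $\pm1$. Thus every short string of $f_N$ on $N$ has its center in $[-1,1]$. If it has length $m$, exactly $\min(a,m)$ of its degrees lie in $[-2a,2a)$. Let $B'$ be the sum of these short strings over all $N$, and let the $\xi_j$ be generators of the strings of length $p$.

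Let $f$ be the quadratic form in the $T_i$ with indeterminate coefficients. It preserves each $N$ and specializes to each $f_N$. So the $f^i\xi_j$, together with a basis of $B'$, form a basis of $B$. The same holds with $f+g_4$ in place of $f$, where $g_4$ is the quartic part of $g$. Indeed, as a polynomial in the coefficients of $f$, the new determinant has the old one as its part of top degree.

Lemma~\ref{window} and \eqref{average} now give
$$p^r\chi(g)\geq p^r\chi(g+f)\geq\sum_{\text{short strings}}[\text{length}].$$
We conclude by \eqref{fourier}, since $\sin(\pi/4)/(p\sin(\pi/4p))=\sqrt2\cos(\pi/4p)\,\theta$.
\end{proof}

Let $\gamma_r$ be the infimum of $\chi(g)$ over all $g\in(x_1,\dots,x_r)^3$ and all fields of characteristic $p$.

\begin{Thm}\label{cubic}
(i) If $r$ is even, then $\gamma_r\geq(1.143\,\theta)^r$.

(ii) If $r\geq1$ and $p\geq60\sqrt r$, then $\gamma_r\geq\eta^r/6$.
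\end{Thm}

\begin{proof}
(i) Let $g\in(x)^3$, and consider $G=g(x+u)-g(x)$ in $2r$ variables. Then $\chi(G)=\chi(g)^2$ and $G(0,x)=0$. Lemma~\ref{split} with $k=4$ and Lemma~\ref{quartic} give $\chi(g)^2\geq\theta^{2r}(\sqrt2\cos(\pi/8))^r$. Finally, $\sqrt2\cos(\pi/8)>1.143^2$.

(ii) Put $f=\sum x_i^3$ and $\chi_1=\chi(x_1^3)$. By \eqref{fourier}, $\chi_1\geq\eta$. Let $B'$ be the sum of the short strings of $f$. As in the previous proof, Lemma~\ref{window} applies to $g+sf$, with $s$ an indeterminate. Take $a=(p-1)/2$. A string of length $m$ and center $\zeta$ has at least $\min(a,m)-|\zeta|/3-1$ degrees in $[-3a/2,3a/2)$. Also $\omega(a,m)\geq\min(m,p-m)/3\geq[m]/3$. By Lemma~\ref{chi}(iii),
$$p^r\chi(g)\geq\tfrac13(p\chi_1)^r-\sum_{\text{short strings}}(|\zeta|/3+1).$$

In one variable there are three strings. Their centers are $0,\pm\frac12$, and the last two have equal length. In $r-1$ variables, give a string of length $m$ the weight $[m]$. By the two tensor rules, the total weight is $(p\chi_1)^{r-1}$, and the center is distributed as a sum of $r-1$ independent symmetric variables bounded by $\frac12$. So the mean of $|\zeta|$ is at most $\sqrt r/2$.

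The tensor product of $\delta_m$ with a block has at most $m$ blocks. Since $\delta_{p-m}$ is the syzygy of $\delta_m$ over $F[T]/(T^p)$, at most $\min(m,p-m)\le2[m]$ of them are short. Adjoining the last variable, we see that the sum above is at most
$$6(p\chi_1)^{r-1}\Big(\frac{\sqrt r}6+\frac76\Big)\le\frac{8\sqrt r}{p\eta}(p\chi_1)^r\le\frac16(p\chi_1)^r.$$
Hence $\chi(g)\geq\chi_1^r/6\geq\eta^r/6$.
\end{proof}

\section{Lower bounds for rings with small second fundamental form}

In this section and the next, $R$ is as in Remark~\ref{reduce}, with $d\geq2$ and $c=n-d\geq1$.

By the Jacobian criterion, some $c\times c$ minor of the Jacobian matrix of $I$ is nonzero in $R$. Normalizing a one-dimensional quotient domain in which it survives gives a point $P$ with $\cO_P$ regular. After a translation and a linear change over $V$, we have coordinates $x_1,\dots,x_d,v_1,\dots,v_c$ with $\cO_P=L[[x]]$ and $v_i\in\m_P^2$.

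Let $\mathcal N$ be the $V$-module of polynomials $Q(x)+\ell(v)$ over $V$ that lie in $\m_P^3$, where $Q$ is a quadratic form and $\ell$ a linear form. It is saturated of rank $c$, so its reduction $\overline{\mathcal N}$ has dimension $c$. Put
$$\mathcal Q=\overline{\mathcal N}\cap K[x],\qquad b=\dim_K\mathcal Q\le c.$$
We regard $\mathcal Q$ as the limit of the second fundamental form at $P$.

Choose a basis $h_1,\dots,h_b,w_1,\dots,w_{c-b}$ of $\mathcal N$ such that the $\bar h_i$ span $\mathcal Q$. The linear parts of the $\bar w_j$ are independent. After renumbering, and writing from now on $v=v_1,\dots,v_b$, the elements $x,v,w$ are coordinates. Subtracting $\tau V$-multiples of the $w_j$ from the $h_i$, we arrange that
\begin{equation}\label{normalform}
v_i\in\m_P^2,\qquad w_j\in\m_P^3,\qquad h_i=Q_i(x)+\ell_i(v)\in\m_P^3,\qquad\bar\ell_i=0.
\end{equation}
The $Q_i$ are independent over $L$. Hence they span the same $L$-space as the quadratic parts of $v_1,\dots,v_b\in L[[x]]$.

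Fix $0\le r<d$ and put $\gamma=\theta^{d-r+1}\gamma_r$. Call a series in $x_1,\dots,x_d$ {\it degenerate} if it has order at least two and its quadratic part is a polynomial in $d-r$ linear forms. Such a series has $\chi\geq\gamma$. This is Lemma~\ref{split} with $k=3$, after adjoining an unused variable if $d-r$ is odd.

\begin{Lma}\label{cluster}
Let $y_1,\dots,y_n$ be coordinates vanishing at $P$. Let $g\in V[[z]]$ be degenerate in $\cO_P$, with $\bar g=\bar y_1^{\,m}$. Consider the following conditions.

(a) The elements $y_2,\dots,y_n,g$ vanish at a point $P'\neq P$.

(b) The elements $y_2,\dots,y_n$ lie in $J=(x_1^2,x_2,\dots,x_d)\cO_P$. The quadratic part of $g$ in $\cO_P$ lies in $L[x_1,\dots,x_{d-r}]$ and has no term in $x_1^2$.

If $m=2$ and one condition holds, or $m=3$ and both hold, then $\epsilon_R\geq\gamma/6$.
\end{Lma}

\begin{proof}
Let $a=\lfloor q/m\rfloor$ and $\fa=(y_2^q,\dots,y_n^q,g^a)$. Then $\bar\fa R\supseteq\m\brq$. We estimate the terms in Lemma~\ref{special}.

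Under (a), the point $P'$ contributes at least $aq^{d-1}$, by \eqref{concave} and Theorem~\ref{known}(i). The point $P$ always contributes at least $(1+\gamma/2)aq^{d-1}$, by Lemma~\ref{chi}(ii).

Under (b), it contributes at least $\lambda(\cO_P/(J\brq,g^a))$. Let $s$ be a new variable. Since $g(s,0,\dots,0)\in s^3L[[s]]$, the series
$$g_s=g-s^{-2}g(s,0,\dots,0)\,x_1^2\in L[[s,x]]$$
reduces to $g$ modulo $s$. It is degenerate at the origin and vanishes at $(s,0,\dots,0)$. Apply Lemma~\ref{special} over $L[[s]]$ to the ring $L[[x]]$, these two points, and the ideal $(x_1(x_1-s),x_2,\dots,x_d)\brq+(g_s^a)$. This gives $\lambda(\cO_P/(J\brq,g^a))\geq(2+\gamma/2)aq^{d-1}$.

In every case $\lambda(R/\m\brq)\geq(m+\gamma/2)aq^{d-1}$, and so $\epsilon_R\geq\gamma/(2m)$.
\end{proof}

\begin{Thm}\label{small}
If $2b+r<d$ and $\epsilon_R<\frac16\theta^{d-r+1}\gamma_r$, then $R$ is a quadratic complete intersection.
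\end{Thm}

\begin{proof}
The hypothesis rules out the situations of Lemma~\ref{cluster}. We draw the consequences in five claims.

\medskip
{\bf Claim (1):} The ring $G=K[x]/(\bar Q_1,\dots,\bar Q_b)$ is a normal domain, and a complete intersection of dimension $d-b$ and multiplicity $2^b$.

Suppose that a nonzero $\bar Q\in\mathcal Q$ is a polynomial in $d-r$ linear forms. After a linear change over $K$, it lies in $K[x_1,\dots,x_{d-r}]$ and its coefficient of $x_1^2$ is $1$. Lift it to $h\in\mathcal N$ and put $g=x_1^2+h-\bar Q$. Then $\bar g=\bar x_1^2$, while the quadratic part of $g$ in $\cO_P$ is $x_1^2-\bar Q$. So (b) holds for the coordinates $x,v,w$, a contradiction.

It follows that the gradient of a nonzero $\bar Q\in\mathcal Q$ vanishes on a subspace of dimension at most $r$. (When $p=2$, note that $\bar Q$ is the square of a linear form on this subspace.) The Jacobian matrix of the $\bar Q_i$ therefore has rank less than $b$ only on a set of dimension at most $r+b-1\le d-b-2$. Every component of $\operatorname{Spec}G$ has dimension at least $d-b$, so it is generically smooth of dimension $d-b$. Serre's criterion shows that $G$ is normal, and being graded with $G_0=K$, it is a domain.

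\medskip
After a linear change, $x_{b+1},\dots,x_d$ is a system of parameters of $G$. Put $u=(v,x_{b+1},\dots,x_d)$. By prime avoidance, we can add elements of $(x,v,w)^3$ to the members of $u$ so that $\bar u$ is a system of parameters of $R$. The relations \eqref{normalform} persist in the new coordinates. For a point $P'\neq P$, let $\rho<1$ be the largest absolute value of its coordinates.

\medskip
{\bf Claim (2):} Every point $P'\neq P$ satisfies $|w_j(P')|\le\rho^2$ for all $j$.

By a linear change over $V$, choose coordinates $y_i$ with $|y_1(P')|=\rho$ and $y_i(P')=0$ for $i>1$. If $|w_j(P')|>\rho^2$, then
$$g=y_1^2-\frac{y_1(P')^2}{w_j(P')}\,w_j$$
reduces to $\bar y_1^2$ and vanishes at $P'$. Its quadratic part in $\cO_P$ is the square of a linear form. So (a) holds, a contradiction.

\medskip
{\bf Claim (3):} If $P'\neq P$ and $v(P')=0$, then $|Q_i(x(P'))|\le\rho^3$ for all $i$.

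By Claim (2), a linear change of $x$ over $V$ gives $x(P')=(\alpha,0,\dots,0)$ with $|\alpha|=\rho$. Take $y_1=x_1$, and let $y_2,\dots,y_n$ consist of $x_2,\dots,x_d$, the $v_i$, and the elements $w_j-w_j(P')\alpha^{-2}x_1^2$. The latter have coefficients in $V$ by Claim (2). All of $y_2,\dots,y_n$ lie in $J$ and vanish at $P'$. Now $h_i(P')=Q_i(x(P'))$. If this has absolute value greater than $\rho^3$, then
$$g=x_1^3-\frac{\alpha^3}{h_i(P')}\,h_i$$
reduces to $\bar x_1^3$, lies in $\m_P^3$, and vanishes at $P'$. So both (a) and (b) hold, a contradiction.

\medskip
{\bf Claim (4):} We have $\e(\bar u;R)\le2^b$, and $R$ is Cohen-Macaulay.

Suppose that $u$ vanishes at a point $P'\neq P$. By Claim (2), $\rho=\max_{i\le b}|x_i(P')|$. The $\bar Q_i$ have no common nonzero root with $x_{b+1}=\dots=x_d=0$, so $\max_i|Q_i(x(P'))|=\rho^2$. This contradicts Claim (3).

The finite $L$-algebra $(\cR/(u))\otimes_VL$ is therefore local, and equals $\cO_P/(u)$. This is the quotient of $L[[x_1,\dots,x_b]]$ by $b$ series whose quadratic leading forms are a regular sequence, so its length is $2^b$. Hence $\cR$ has rank at most $2^b$ over $V[[u]]$. That rank is $\e((\tau,u);\cR)=\e(\bar u;R)$. Finally, $\epsilon_R<\theta^{2b}\le2^{-b}\le1/\e(R)$, and Theorem~\ref{known}(ii) applies.

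\medskip
{\bf Claim (5):} The ring $A=R/(\bar v)$ has associated graded ring $G$.

By Claim (4), $A$ is Cohen-Macaulay of dimension $d-b$, we have $\e(A)\le2^b$, and $\tau$ is a nonzerodivisor on $\cR/(v)$. We first show that, in $\cR/(v)$, each $w_j$ is integral over $(x,w)^2$ and each $Q_i$ is integral over $(x,w)^3$.

Otherwise one of these elements $f$ is not integral over the corresponding ideal $\fb$ in the quotient $D$ of $\cR/(v)$ by some minimal prime. Then $\m_D$ and $\fb/f$ generate a maximal ideal of $D[\fb/f]$. In the completion at that ideal, choose a one-dimensional prime not containing $\tau f$, and normalize the quotient. This yields a point $P'\neq P$ with $v(P')=0$, at which $f$ is larger in absolute value than every element of $\fb$. Claims (2) and (3) forbid this.

Reducing modulo $\tau$, we see that the $w_j$ and the $\bar Q_i$ are nilpotent in $\gr A$, viewed as a quotient of $K[x,w]$. Thus $(\gr A)_{\rm red}$ is a quotient of the domain $G$ of the same dimension, and so equals $G$. Since $\e(A)\le2^b=\e(G)$, the ring $\gr A$ is generically reduced.

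Let $T$ be the extended Rees algebra $A[t,\m_At^{-1}]$, localized at its homogeneous maximal ideal. We have shown that $tT$ has a single minimal prime $\fp$, that $tT_\fp=\fp T_\fp$, and that $T/\fp$ is normal. As $A$ is unmixed, all associated primes of $T$ have dimension $d-b+1$, and so they lie in $\fp$. Hence $T$ embeds in the discrete valuation ring $T_\fp$. Theorem~\ref{known}(iii) gives $tT=\fp$, that is, $\gr A=G$.

\medskip
To finish, note that $A$ has embedding dimension $n-b$, while $G$ has embedding dimension $d$. So $c=b$. By Claim (5), there are $f_1,\dots,f_c\in I$ whose quadratic parts $f_i^*$ are congruent to $\bar Q_i$ modulo $\bar v$. Then $f^*,\bar v$ is a regular sequence with quotient the domain $G$, so $K[z]/(f^*)$ is a domain. It is the associated graded ring of $K[[z]]/(f)$. Thus $(f)$ is a prime of height $c$, and $I=(f)$.
\end{proof}

\section{Lower bounds for rings with large second fundamental form}

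We keep the coordinates $x,v,w$ of \eqref{normalform}.

\begin{Thm}\label{large}
There is an absolute constant $d_1$ such that $\epsilon_R>0.723^d$ whenever $d\geq d_1$ and $b\geq0.411\,d$.
\end{Thm}

\begin{proof}
Put $j=\lceil0.411\,d\rceil\le b$, $a=\lfloor5q/8\rfloor$, $t=a/q$ and $N=\binom{d+2}2$. Write $\lambda(R/\m\brq)=q^d(1+\epsilon_q)$, so that $\epsilon_q\geq0$. Let $\mathfrak c\subseteq R$ be generated by the reductions of the coordinates other than $v_1,\dots,v_j$, and set
$$H(a_1,\dots,a_j)=q^{-d}\lambda\big(R/(\mathfrak c\brq,\bar v_1^{a_1},\dots,\bar v_j^{a_j})\big).$$

{\bf Claim (1):} $t^{-j}H(a,\dots,a)\le1+\left(\frac{2-t}t\right)^j(1+N/2)\,\epsilon_q$.

Let $\fb$ be the kernel of $V[[z]]\to\cO_P/\m_P^3$. The quotient by $\fb$ is $V$-free of rank $N$, so $\lambda(R/\bar\fb R)=N$. Lemma~\ref{special} gives $\lambda(R/\bar\fb\brq R)\geq Nq^d$. An element of $\fb$ differs from an element of $\mathcal N$ by an element of $(x)^3+(v,w)(x,v,w)$. Hence $\bar\fb R\subseteq(\bar w)+\m^2$.

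So $\bar\fb R$ lies in the ideal of colength two obtained from the generators $\bar x,\bar v,\bar w$ of $\m$ by replacing $\bar v_i$ with $\bar v_i^2$. Theorem~\ref{known}(i) gives
$$H(q,\dots,2q,\dots,q)\geq N-(N-2)(1+\epsilon_q)\geq2-N\epsilon_q,$$
where $2q$ is in position $i$. By \eqref{concave}, replacing the first $i-1$ entries with $a$ leaves a value of at least $t^{i-1}(2-N\epsilon_q)$.

Write $H(a,\dots,a,q,\dots,q)=t^i(1+\sigma_i)$, where $a$ occurs $i$ times. Concavity in position $i$, at $a<q<2q$, gives
$$t(1+\sigma_i)\le(2-t)(1+\sigma_{i-1})-(1-t)(2-N\epsilon_q).$$
Equivalently, $\sigma_i+N\epsilon_q/2\le\frac{2-t}t(\sigma_{i-1}+N\epsilon_q/2)$. Since $\sigma_0=\epsilon_q$, the claim follows.

\medskip
{\bf Claim (2):} There is an absolute $\sigma>0$ such that $\liminf_qt^{-j}H(a,\dots,a)\geq1+\sigma$ once $d$ exceeds an absolute constant.

Let $W=L[[x]]/(x)\brq$ and $\mu=\dim W/(v_1^a,\dots,v_j^a)$. By Lemma~\ref{special}, $q^dH(a,\dots,a)\geq\mu$. Make
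$$M=W[T_1,\dots,T_j]/(T_1^a,\dots,T_j^a)$$
a module over $E=L[S_1,\dots,S_j]/(S)\brq$ by letting $S_i$ act as $v_i-T_i$. It is generated by $\mu$ elements. Give the $x_i$ degree $1$ and the $T_i$ degree $2$. Then $M_{\geq s}$ is an $E$-submodule, and $(S)^mM_{\geq s}\subseteq M_{\geq s+2m}$.

Let $D_m$ be the number of monomials of $E$ in the $m$ middle degrees. For a monomial ideal $U\subseteq E$, the monomials of $U$ outside $(S)^mU$ meet each divisibility chain at most $m$ times. So $\dim U/(S)^mU\le D_m$ by Theorem~\ref{known}(iv). The same bound holds for any ideal, since ${\rm in}((S)^mU)\supseteq(S)^m{\rm in}(U)$. A submodule of $E^\mu$ is an iterated extension of $\mu$ ideals, and so satisfies the bound $\mu D_m$. Applying this to the preimage of $M_{\geq s}$, we get
$$\frac{\dim M_{[s,s+2m)}}{\dim M}\le\frac{\mu}{t^jq^d}\cdot\frac{D_m}{\dim E}.$$

Take $m=\lfloor q\sqrt d\rfloor$, center the interval $[s,s+2m)$ at the middle degree of $M$, and let $q\to\infty$. The fractions $\dim M_{[s,s+2m)}/\dim M$ and $D_m/\dim E$ tend to $\Pr(|Y|\le1)$ and $\Pr(|Y'|\le1)$, where
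$$Y=\frac1{\sqrt d}\Big(\sum_{i\le d}X_i+\frac54\sum_{i\le j}X_i'\Big),\qquad Y'=\frac2{\sqrt d}\sum_{i\le j}X_i',$$
and the $X_i,X_i'$ are independent and uniform on $[-\frac12,\frac12]$. These probabilities depend only on $d$. As $d\to\infty$, the variables $Y$ and $Y'$ tend to centered Gaussians. Their variances are $(1+\frac{25}{16}\cdot0.411)/12<1.643/12$ and $1.644/12$. So the ratio of the two probabilities has a limit greater than $1$, which proves the claim.

\medskip
As $q\to\infty$ we have $(2-t)/t\to11/5$. The two claims give $\epsilon_R\geq\sigma(5/11)^j/(1+N/2)$. Since $(5/11)^{0.411}=0.7232\ldots$, the theorem follows.
\end{proof}

\section{The generic complete intersection}

The first lemma is the usual deformation argument; compare \cite{ES, CM}.

\begin{Lma}\label{generic}
If $R$ is a complete intersection of dimension $d$ and embedding codimension $c'\geq c$, then $\ehk(R)\geq\ehk(R_{p,d,c})$.
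\end{Lma}

\begin{proof}
Write $\widehat R=K[[z_1,\dots,z_{d+c'}]]/(f_1,\dots,f_{c'})$ with $f_i\in(z)^2$. For $i>c$, replace $f_i$ with $f_i+sz_{d+i}$ over $K(s)$. This does not increase the colength of $(z)\brq$. The new equations eliminate $c'-c$ variables, and leave $c$ series of order at least two in $d+c$ variables. These are specializations of the equations of $R_{p,d,c}$.
\end{proof}

\begin{Thm}\label{upper}
There is an absolute constant $C$ such that, for $1\le c\le d/2$ and all $p$,
$$\ehk(R_{p,d,c})\le1+(Cd/c)^{2c}\,\theta^d.$$
\end{Thm}

\begin{proof}
Let $s=\lfloor d/2\rfloor$. Take variables $u_l$ of weight $l$ and $u_l'$ of weight $-l$ for $1\le l\le s$, and one more variable of weight $0$ if $d$ is odd. For $0\le i<c$, the quadric
$$Q_i=\sum_{l=1}^{s-i}u_{l+i}u_l'$$
has weight $i$, and $\chi(Q_i)\le\theta^{d-2c}$. By Lemma~\ref{generic}, it suffices to bound $\ehk(R)$ for the complete intersection $R$ defined by $y_i^2=Q_i$, where the $y_i$ are new variables.

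Let $W$ be the polynomial ring over $\mathbf F_p$ in the $d$ weighted variables, modulo their $q$th powers. Multiplication by $y^2$ on $\mathbf F_p[y]/(y^q)$ has two blocks, of lengths $\lfloor q/2\rfloor$ and $\lceil q/2\rceil$. Therefore
\begin{equation}\label{sum}
\lambda(R/\m\brq)=\sum\dim W/(Q_0^{a_0},\dots,Q_{c-1}^{a_{c-1}}),
\end{equation}
summed over the $2^c$ ways of choosing a block, of length $a_i$, for each $i$. Fix one such choice.

Put $\nu=c/d^2$. For a vector space $M$ graded by weight, set $\|M\|=\sum_w\exp(\nu w/q)\dim M_w$. The weights of $W$ are at most $qd^2$ in absolute value. So for a subquotient $M$ of $W$, the numbers $\|M\|$ and $\dim M$ agree up to a factor $\exp(c)$. For a graded quotient $M$ of $W$, define
$$h_i(M)=\|(0:_MQ_i^{a_i})/Q_i^{q-a_i}M\|+\|(0:_MQ_i^{q-a_i})/Q_i^{a_i}M\|.$$
Both subquotients have dimension $\dim M/Q_i^{a_i}M+\dim M/Q_i^{q-a_i}M-\dim M$. From Lemma~\ref{chi}(iii) we get
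$$h_i(W)\le h:=12\exp(c)\,\theta^{d-2c}q^d,$$
and from \eqref{concave} we get
\begin{equation}\label{step}
\dim M/Q_i^{a_i}M\le\frac{a_i}q\dim M+\exp(c)\,h_i(M).
\end{equation}

{\bf Claim:} There is an absolute constant $C_1\geq1$ such that, for $l\neq i$,
$$h_i(M/Q_l^{a_l}M)\le\frac{C_1}{\nu|i-l|}\big(h_i(M)+h_l(M)\big).$$

For a graded $W$-module $U$, form the $\mathbf Z$-indexed complex of copies of $U$ whose differentials are alternately $Q_i^{a_i}$ and $Q_i^{q-a_i}$. Shift its terms so that the differentials preserve weights and the term in position $0$ is $U$. Let $n_j(U)$ be the norm of the $j$th cohomology. Then $n_{j+2}(U)=\exp(-\nu i)\,n_j(U)$.

Put $M'=M/Q_l^{a_l}M$ and $M''=M/Q_l^{q-a_l}M$. There is an exact sequence
$$0\to Z\to M''\xrightarrow{\,Q_l^{a_l}\,}M\to M'\to0,\qquad\|Z\|\le h_l(M).$$
Split it into two short exact sequences and pass to cohomology. For $0\le j\le2$ we obtain
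$$n_j(M')=\exp(\nu la_l/q)\,n_{j+1}(M'')+O\big(h_i(M)+h_l(M)\big).$$
The implied constant is absolute, because each shift changes norms by a factor $\exp(O(\nu c))$ and $\nu c\le1/4$. The same formula holds with $M'$ and $M''$ interchanged and $q-a_l$ in place of $a_l$. Combining the two, we find for $j=0,1$ that
$$\big|1-\exp(\nu(l-i))\big|\,n_j(M')=O\big(h_i(M)+h_l(M)\big).$$
The factor on the left is at least $\nu|i-l|/2$, and the claim follows.

\medskip
We now order the indices greedily, as for Leja points. Having chosen $i_1,\dots,i_k$, put $\pi_k(i)=\prod_{l\le k}|i-i_l|$, and let $i_{k+1}$ maximize $\pi_k$ among the remaining indices. Let $W_k$ be the quotient of $W$ by the $Q_i^{a_i}$ with $i\in\{i_1,\dots,i_k\}$. By the claim and induction, every remaining index $i$ satisfies
$$h_i(W_k)\le(2C_1/\nu)^k\,h/\pi_k(i).$$
Since $\pi_k(i)\geq\lfloor k/2\rfloor!\,\lceil k/2\rceil!\geq k!/2^k$ and $c^k/k!\le\exp(c)$, this is at most $(4C_1d^2/c^2)^c\exp(c)\,h$.

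Apply \eqref{step} $c$ times to each term of \eqref{sum}. The main terms $q^d\prod(a_i/q)$ add up to $q^d$. The errors add up to at most $2^cc\exp(2c)(4C_1d^2/c^2)^ch$. As $\theta^{-1}<\pi/2$, this is at most $(Cd/c)^{2c}\theta^dq^d$ for an absolute constant $C$.
\end{proof}

\section{The Watanabe-Yoshida inequality in higher embedding codimension}

\begin{proof}[Proof of Theorem~\ref{gap}]
We may assume that $R$ is nonregular and is as in Remark~\ref{reduce}. Since $1.02\,\theta<0.723$, Theorem~\ref{large} gives $b<0.411\,d$ for $d\geq d_1$. Let $r$ be the largest even integer not exceeding $0.178\,d$, so that $2b+r<d$. We have $1.143^{0.178}>1.024$ and $\theta>2/\pi$. By Theorem~\ref{cubic}(i), once $d$ exceeds an absolute constant,
$$\tfrac16\theta^{d-r+1}\gamma_r\geq\tfrac16(1.143)^r\theta^{d+1}>(1.02\,\theta)^d\geq\epsilon_R.$$
Theorem~\ref{small} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{min}]
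Choose $0<\kappa\le\min(1/2,1/d_0)$ such that $(C/s)^{2s}\le1.02$ for $0<s\le\kappa$. If $1\le c\le\kappa d$, then $d\geq d_0$, and Theorem~\ref{upper} gives $\ehk(R_{p,d,c})\le1+(1.02\,\theta)^d$. Suppose that $\ehk(R)\le\ehk(R_{p,d,c})$. Then $R$ is a quadratic complete intersection by Theorem~\ref{gap}, and equality holds by Lemma~\ref{generic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Again we use Remark~\ref{reduce}. As $b\le c$, Theorem~\ref{small} gives $\epsilon_R\geq\frac16\theta^{d-r+1}\gamma_r$ for $0\le r<d-2c$. For (i), let $r$ be the even one of $d-2c-1$ and $d-2c-2$. For (ii), let $r=d-2c-1$. In both cases Theorem~\ref{cubic} gives the stated lower bound.

For the cubic hypersurface, $x_0^3$ has three blocks on $K[x_0]/(x_0^q)$, and their lengths add up to $q$. Arguing as in \eqref{sum} and using Lemma~\ref{chi}, we get $\epsilon\le9\chi(x_1^3)^d$. Concavity of the sine gives
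$$\chi(x_1^3)\le\frac{3\sin(\pi/3)}{p\sin(\pi/p)}\le\eta\,(1+2p^{-2}).$$
For $p\geq60\sqrt d$ this yields $\epsilon\le10\eta^d$.
\end{proof}

\begin{Rem}\label{range}
The inequality of Theorem~\ref{min} fails for $c=2d$ and large $d$. To see this, let $R=R_{p,d,c}$, with equations $f_i$. The ring $B_q=K[[z]]/(z)\brq$ is generated over $K[f]$ by $\lambda(R/\m\brq)$ elements. Hence
$$\lambda(B_q/(z)^s)\le\lambda(R/\m\brq)\cdot\#\{\alpha\in\{0,\dots,q-1\}^c:2|\alpha|<s\}.$$
Multiply by $\exp(-s/q)$, sum over $s$, and let $q\to\infty$. With $t=\exp(-1)$ this gives $\ehk(R)\geq(1-t)^d(2/(1+t))^c$, which exceeds $1.35^d$ for $c=2d$. On the other hand, take the cone over the rational normal curve of degree $c+1$ and adjoin $d-2$ variables. This ring has embedding codimension $c$, and its Hilbert-Kunz multiplicity is at most its multiplicity $c+1$.
\end{Rem}

\begin{Rem}
The cubic hypersurface shows that a bound as in Theorem~\ref{gap} must decay exponentially with $d$. That example is a complete intersection, however. We do not know whether $\epsilon_R$ is bounded below by a positive absolute constant for formally unmixed rings that are not complete intersections. Aberbach and Enescu \cite[Section 4]{AE2} obtain such bounds in multiplicity at most five.
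\end{Rem}

\end{document}
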